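# Orbits of dense groups of isometries: a local limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local limit theorem for symmetric, finitely supported random walks with algebraic entries on any non-compact simple Lie group. The only further hypothesis is that returning near the identity within a proper connected subgroup be exponentially less likely than returning near the identity. For isometries of the hyperbolic plane, this is a strict inequality between two spectral radii, and it is necessary and sufficient when the generated group is non-elementary word hyperbolic, for instance free. We deduce exact orbit-counting asymptotics for dense free groups. The main step is a spectral gap at high frequencies, which we show to be equivalent to the hypothesis.

## 1. Introduction

The question already arises for $G=PSL(2,\mathbb R)$, acting on the hyperbolic plane with base point $o$. Let $\mu$ be a symmetric probability measure on $G$ with finite support. Write $\mu^n$ for its convolution powers and $\Gamma$ for the group generated by its support. There are two ways of measuring how often the random walk comes back.

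**Definition 1.1.** The **spectral radius in $\Gamma$** and the **spectral radius in $G$** are
$$\sigma_\Gamma=\limsup_{n\to\infty}\mu^{2n}(\{1\})^{1/2n},\qquad \sigma=\limsup_{n\to\infty}\mu^{2n}(\{g: d(o,go)\le1\})^{1/2n}.$$

The first number distinguishes the elements of $\Gamma$, while the second only sees where they send $o$. They agree when $\Gamma$ is discrete. This is the same contrast as the one between critical exponent and entropy in Mercat's study of non-discrete semigroups of isometries [Me].

For a discrete group, the growth of orbits is known well beyond its exponential rate (see [Ro]). For a dense group, one hopes that the overlaps of the orbit make it behave like a continuous distribution, for which the following is known.

**Theorem 1.2 (Bougerol [Bo]).** *Suppose instead that $\mu$ is symmetric, compactly supported and absolutely continuous. Then $n^{3/2}\sigma^{-n}\mu^n$ converges to a measure with a positive continuous density.*

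The equidistribution problem for finitely many isometries goes back to Arnold and Krylov [AK]. In Euclidean space it was solved by Kazhdan, Guivarc'h and Varjú (see [Va]). On non-compact simple groups, the only finitely supported measures for which I know a local limit theorem are those of Kogler [Ko]. They lie very close to the identity and satisfy a strong Diophantine condition, and his theorem is stated on the symmetric space.

### 1.1. Presentation of the results

Let $G$ be a connected, non-compact, simple real Lie group with trivial centre, viewed in $GL(\mathfrak g)$. Let $B_R$ be the closed ball of radius $R$ about $1$ for a left-invariant Riemannian metric. Let $\mu$ be symmetric and finitely supported. We say that $\mu$ has **algebraic entries** if the elements of its support have algebraic matrices in some common basis of $\mathfrak g$. Set
$$\sigma=\limsup_{n\to\infty}\mu^{2n}(B_1)^{1/2n},\qquad \sigma_*=\limsup_{n\to\infty}\ \sup_H\ \mu^{2n}(H\cap B_1)^{1/2n},$$
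where $H$ runs over the proper closed connected subgroups of $G$, including $\{1\}$. Thus $\sigma_\Gamma\le\sigma_*\le\sigma$.

Let $p$ be the real rank of $G$ plus twice the number of indivisible positive restricted roots. In rank one, $p=3$.

**Theorem 1.3.** *Let $\mu$ be a symmetric, finitely supported probability measure on $G$ with algebraic entries. If $\sigma_*<\sigma$, there is a continuous function $\psi>0$ on $G$ such that, for every $f\in C_c(G)$,*
$$\lim_{n\to\infty}\ n^{p/2}\,\sigma^{-n}\int f\,d\mu^n=\int_G f(g)\,\psi(g)\,dg .$$

The support need not be close to the identity, and no condition is placed on the heights of the entries. In the hyperbolic plane the hypothesis takes a simple form.

**Corollary 1.4.** *Let $G=PSL(2,\mathbb R)$, and let $\mu$ be symmetric and finitely supported, with algebraic entries. If $\sigma_\Gamma<\sigma$, the conclusion of Theorem 1.3 holds. If $\Gamma$ is a non-elementary word hyperbolic group, the converse is true.*

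We also obtain exact orbit counts. Here $|\gamma|$ denotes word length.

**Corollary 1.5.** *Let $\Gamma<PSL(2,\mathbb R)$ be freely generated by $k\ge2$ matrices with algebraic entries. Suppose that*
$$z:=\limsup_{n\to\infty}\ \#\{\gamma\in\Gamma:\ |\gamma|=n,\ d(o,\gamma o)\le1\}^{1/n}>\sqrt{2k-1}.$$
*Then there is a continuous function $\Psi>0$ on $\mathbb H^2$ such that, for every bounded Borel set $E$ with boundary of area zero,*
$$\lim_{n\to\infty}\ n^{3/2}z^{-n}\ \#\{\gamma\in\Gamma:\ |\gamma|=n,\ \gamma o\in E\}=\int_E\Psi .$$

The hypothesis can be checked in practice.

**Corollary 1.6.** *In the setting of Corollary 1.4, the local limit theorem holds in each of the following cases.*

1. *The measure $\mu$ is uniform on $k\geq2$ free generators and their inverses, and each generator satisfies $\cosh d(o,go)<k^2/(2k-1)$.*
2. *The group $\Gamma$ is not virtually solvable, the atoms of $\mu$ have mass at least $w>0$, and they move $o$ by at most $\varepsilon(w)$. Here $\varepsilon(w)>0$ depends only on $w$.*

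For example, case 1 applies to $\begin{pmatrix}1&t\\0&1\end{pmatrix}$ and $\begin{pmatrix}1&0\\t&1\end{pmatrix}$ with $t=\sqrt2-1$. These generate a free group because the Galois conjugate of $t$ has modulus greater than $2$.

The main step towards Theorem 1.3 gives the following characterisation.

**Theorem 1.7.** *Let $\mu$ be symmetric and finitely supported, with algebraic entries. The following are equivalent.*

1. *$\sigma_*<\sigma$.*
2. *There is $\sigma'<\sigma$ such that $\limsup_j\|\mu*F_j\|_2\le\sigma'$ for every sequence of unit vectors $F_j\in L^2(G)$ that are supported in a common compact set and tend weakly to $0$.*

Bourgain and Yehudayoff [BY] for $SL(2,\mathbb R)$, and Boutonnet, Ioana and Salehi Golsefidy [BISG] in general, constructed special measures near the identity having such a restricted spectral gap. Theorem 1.7 decides the question for a given measure.

The proof follows the flattening-and-mixing strategy of Bourgain and Gamburd [BG], and uses the flattening lemma of [BISG], which extends that of Benoist and de Saxcé [BdS]. The passage from a spectral gap to a local limit theorem follows the Fourier method of [Bo] and [Ko]. The new point is to flatten the walk *conditioned to return to a ball*. This gains a factor, relative to $\sigma$, that does not depend on the radius of the ball. Amenability of the Iwasawa subgroup $AN$ then allows us to remove the ball.

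**Remark 1.8.** We do not treat non-symmetric measures or transcendental entries. The inequality $\sigma_*<\sigma$ implies that $\Gamma$ is dense (Lemma 2.1), but we do not claim the reverse implication.

### 1.2. Organisation of the article

Section 2 sets up the tools. In Section 3 we show that the returning walk avoids neighbourhoods of subgroups. Section 4 establishes the spectral gap at high frequencies and proves Theorem 1.7. Section 5 describes the top of the spectrum. Theorem 1.3 is proved in Section 6, and the corollaries in Section 7.

## 2. The setting

Throughout, $\mu$ is symmetric and finitely supported, and $D=\dim G$. The letter $C$ denotes constants depending only on $G$ and $\mu$, and $C_R$ may also depend on $R$. They can change from line to line. The Haar measure of a set $E$ is $|E|$. For a unitary representation $\pi$ and a finite measure $\nu$, we put $\pi(\nu)=\int\pi(g)\,d\nu(g)$.

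### 2.1. The spectral radius

Let $\lambda$ be the left regular representation on $L^2(G)$, and let $T=\lambda(\mu)$.

**Lemma 2.1.**

1. *For every $R>0$ we have $\limsup\mu^{2n}(B_R)^{1/2n}=\|T\|=\sigma$, and $\mu^n(B_R)\le C_R\sigma^n$.*
2. *If $\sigma_*<\sigma$, then $\Gamma$ is dense in $G$.*

*Proof.* We have $|B_1|\,\mu^n(B_R)\le\langle T^n1_{B_1},1_{B_{R+1}}\rangle\le C_R\|T\|^n$.

Conversely, the functions $F=1_{B_\varepsilon g}$ with $g\in G$ and $\varepsilon\le R/2$ span a dense subspace. They satisfy $\langle T^{2n}F,F\rangle\le|B_\varepsilon|\,\mu^{2n}(B_R)$. Since $T$ is self-adjoint, point 1 follows from the spectral theorem.

If $\Gamma$ is not dense, let $H$ be the identity component of its closure. Then $\Gamma\cap B_R\subset H$ for small $R$, so $\sigma_*=\sigma$ by point 1. ∎

### 2.2. Induced representations

Fix an Iwasawa decomposition $G=KAN$. Put $S=AN$, let $\mathfrak a$ be the Lie algebra of $A$, and let $M$ be the centraliser of $A$ in $K$. For $g\in G$ and $k\in K$, write
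$$gk=(g\cdot k)\,s(g,k),\qquad g\cdot k\in K,\quad s(g,k)\in\exp(a(g,k))N,\quad a(g,k)\in\mathfrak a .$$
Let $J(g,k)$ be the Jacobian of $k\mapsto g\cdot k$ for the Haar probability measure on $K$.

A unitary representation $(\tau,\mathcal V)$ of $S$ induces a unitary representation $\pi_\tau$ of $G$ on $L^2(K;\mathcal V)$:
$$(\pi_\tau(g)F)(g\cdot k)=J(g,k)^{-1/2}\,\tau(s(g,k))F(k).$$
Three cases will be used:

- If $\tau$ is the left regular representation $\lambda_S$, then $\pi_\tau\simeq\lambda$.
- If $\tau$ is trivial, we write $\pi_{\mathbf 1}$. It acts on $L^2(K)$ and preserves positivity.
- If $\tau(\exp(X)n)=e^{ir(X)}$ with $r\in\mathfrak a^*$, the restriction of $\pi_\tau$ to $L^2(K/M)$ is the spherical principal series $\varpi_r$.

The next lemma combines Herz's majorisation principle [He] with the amenability of $S$. We write $|F|$ for the function $k\mapsto\|F(k)\|$.

**Lemma 2.2.**

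1. *We have $|\langle\pi_\tau(g)F,F\rangle|\le\langle\pi_{\mathbf 1}(g)|F|,|F|\rangle$.*
2. *For every $\varepsilon>0$ there are $R,C_0$ with the following property. For each $\tau$, there is an isometry $\iota$ from the space of $\pi_\tau$ into that of $\pi'=\pi_{\tau\otimes\lambda_S}$ such that*
$$\|\pi'(\mu)\iota-\iota\pi_\tau(\mu)\|\le\varepsilon,\qquad \|\pi'(g)\iota-\iota\pi_\tau(g)\|\le C_0\,d(1,g),$$
*and $\langle\pi'(g)\iota F,\iota F\rangle=0$ for all $F$ and all $g\notin B_R$.*
3. *We have $\|\pi_\tau(\mu)\|\le\|\pi_{\mathbf 1}(\mu)\|=\sigma$.*

*Proof.* Point 1 is the Cauchy–Schwarz inequality in $\mathcal V$.

The elements $s(g,k)$ with $g\in\operatorname{supp}\mu$ and $k\in K$ form a compact set. Since $S$ is amenable, there is a unit vector $\xi\in C_c^\infty(S)$ that each of them moves by at most $\varepsilon$. Set $(\iota F)(k)=F(k)\otimes\xi$. Then
$$\|\pi'(g)\iota-\iota\pi_\tau(g)\|\le\sup_{k}\|\lambda_S(s(g,k))\xi-\xi\|,$$
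which gives both inequalities of point 2. If the matrix coefficient is non-zero at $g$, then $s(g,k)\in(\operatorname{supp}\xi)(\operatorname{supp}\xi)^{-1}$ for some $k$. This confines $g$ to a fixed compact set.

Point 1 gives $\|\pi_\tau(\mu)\|\le\|\pi_{\mathbf 1}(\mu)\|$, and in particular $\sigma\le\|\pi_{\mathbf 1}(\mu)\|$. Point 2, with $\tau$ trivial, gives $\|\pi_{\mathbf 1}(\mu)\|\le\sigma+\varepsilon$. ∎

### 2.3. Frequencies

The conjugates of a restricted root vector span $\mathfrak g$, because they span an ideal. We can therefore fix a basis $X_1,\dots,X_D$ of $\mathfrak g$, and elements $Z_i\in\mathfrak g$, with $[Z_i,X_i]=X_i$.

For a unitary representation $\pi$, let $\Omega\ge1$ be the self-adjoint operator defined by the closed quadratic form
$$\|\Omega v\|^2=\|v\|^2+\sum_i\|d\pi(X_i)v\|^2 .$$
For integers $j\ge0$, let $\Pi_j$ be the spectral projection of $\Omega$ on $[e^j,e^{j+1})$. We say that $v$ has **frequencies in $I$** if $\Pi_jv=0$ for all $j\notin I$.

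Fix a smooth, compactly supported probability density $\omega$ on $\mathbb R$. For large $\Lambda$, let $\Phi_\Lambda$ be the law of
$$\exp(b_DX_D/\Lambda)\cdots\exp(b_1X_1/\Lambda),$$
where the $b_i$ are independent with density $\omega$. This measure has a smooth density supported in $B_{C/\Lambda}$, whose gradient has $L^1$ norm at most $C\Lambda$.

**Lemma 2.3.** *In every unitary representation,*

1. $\|\pi(g)v-v\|\le C\,d(1,g)\,\|\Omega v\|$;
2. $\|\pi(\Phi_\Lambda)v\|\le C\Lambda\,\|\Omega^{-1}v\|$;
3. $\|\Pi_i\,\pi(\mu)^2\,\Pi_j\|\le Ce^{-|i-j|}$.

*Proof.* For point 1, integrate along a geodesic. For point 2, the gradient bound gives $\|\Omega\,\pi(\Phi_\Lambda)^*\|\le C\Lambda$, and we take adjoints.

For point 3, we have $\|\Omega\pi(g)v\|\le C\|\Omega v\|$ for $g\in\operatorname{supp}\mu^2$, since $\operatorname{Ad}g$ is bounded there. This gives the bound $Ce^{j-i}$. Self-adjointness gives $Ce^{i-j}$. ∎

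### 2.4. Flattening

Let $P_\delta$ be the normalised indicator function of $\{g\in G:\|g-1\|<\delta\}$. Let $H^{(\rho)}$ be the $\rho$-neighbourhood of $H$. Both refer to the Hilbert–Schmidt norm, whose distance is equivalent to $d$ on compact sets.

**Lemma 2.4 ([BISG, Lemma 4.1]).** *Given $\alpha,\kappa>0$, there is $\varepsilon_0>0$ such that the following holds for all sufficiently small $\delta$. Let $\nu$ be a symmetric probability measure on $G$ such that*

1. *$\nu$ is supported in $\{g:\|g-1\|<\delta^{-\varepsilon_0}\}$;*
2. *$\|\nu*P_\delta\|_2\ge\delta^{-\alpha}$;*
3. *$(\nu*\nu)(H^{(\rho)})\le\delta^{-\varepsilon_0}\rho^\kappa$ for all $\rho\ge\delta$ and all proper closed connected subgroups $H$.*

*Then $\|\nu*\nu*P_\delta\|_2\le\delta^{\varepsilon_0}\|\nu*P_\delta\|_2$.*

From now until the end of Section 6, except in the proof of Theorem 1.7, **we assume that $\mu$ has algebraic entries and that $\sigma_*<\sigma$**. In particular $\Gamma$ is dense.

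## 3. Escaping from subgroups

Let $Y$ be the compact space of proper non-zero subspaces of $\mathfrak g$. We give it the distance $d(y,y')=\|\mathrm{pr}_y-\mathrm{pr}_{y'}\|$, where $\mathrm{pr}_y$ is the orthogonal projection on $y$. Bounded subsets of $G$ act on $Y$ by uniformly Lipschitz maps. Since $G$ is simple, it fixes no point of $Y$.

The following lemma is the only place where algebraicity is used. It is a variant of the passage from approximate to exact subgroups in [BdS].

**Lemma 3.1.** *There are $C_1\ge1$ and $N_0,m_0$ such that, for every $m\ge m_0$ and $y\in Y$, the set*
$$\Sigma=\{u\in B_1\cap\operatorname{supp}\mu^{2m}:\ d(uy,y)\le e^{-C_1m}\}$$
*lies in a proper closed subgroup of $G$ with at most $N_0$ connected components.*

*Proof.* Let $\mathcal A\subset\operatorname{End}(\mathfrak g)$ be the real algebra spanned by $G$, and let $N_1$ be its dimension. Fix a basis $g_1,\dots,g_{N_1}$ of $\mathcal A$ consisting of elements of $\Gamma$. Consider the seminorm
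$$\ell_y(x)=\|(1-\mathrm{pr}_y)\,x\,\mathrm{pr}_y\|.$$
By compactness of $Y$, we have $\max_i\ell_y(g_i)\ge1/C$ for every $y$. Moreover,
$$\ell_y(u)\le\|u\|\,d(uy,y),\qquad \ell_y(xx')\le\ell_y(x)\|x'\|+\|x\|\ell_y(x').$$

Let $\mathcal B$ be the unital algebra generated by $\Sigma$, and suppose that $\mathcal B=\mathcal A$. Then $\mathcal A$ has a basis $w_1,\dots,w_{N_1}$ made of products of at most $N_1$ elements of $\Sigma$. These products have bounded norm and satisfy $\ell_y(w_j)\le Ce^{-C_1m}$.

Write $g_i=\sum_jc_{ij}w_j$, and compute the $c_{ij}$ by Cramer's rule. The numerators are bounded. The denominator is a non-zero element of a fixed number field, and its conjugates and its own denominator are bounded by $e^{Cm}$. By Liouville's inequality, $|c_{ij}|\le e^{C'm}$, with $C'$ independent of $C_1$. Hence $\ell_y(g_i)\le Ce^{(C'-C_1)m}$ for all $i$. This is impossible when $C_1>C'$ and $m$ is large.

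Therefore $\mathcal B\ne\mathcal A$. The set $G\cap\mathcal B$ is then a proper closed subgroup containing $\Sigma$; it is stable under inversion by the Cayley–Hamilton theorem. The intersections of $G$ with linear subspaces form a semialgebraic family, so their numbers of connected components are bounded [BCR, Chapter 9]. ∎

**Proposition 3.2.** *There is $\kappa>0$, independent of $R$, such that for all $R\ge1$, $n\geq1$, $y,y'\in Y$ and $\rho\ge e^{-n}$,*
$$\mu^n\{u\in B_R:\ d(uy,y')\le\rho\}\le C_R\,\sigma^n\rho^\kappa .$$

*Proof.* Choose $c_0>0$, and increase $m_0$, so that
$$\mu^{2m}(H\cap B_1)\le(\sigma e^{-c_0})^{2m}\tag{1}$$
for all $m\ge m_0$ and all proper closed connected subgroups $H$.

Using a maximal $\frac14$-separated set, partition $G$ into Borel cells $Q$ with $g_QB_{1/9}\subset Q\subset g_QB_{1/4}$. Then $Q^{-1}Q\subset B_1$. By symmetry of $\mu$, for every $l\ge0$,
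$$\sum_Q\mu^l(Q)^2\le\mu^{2l}(B_1)\le C\sigma^{2l}.\tag{2}$$
Write $Q'\sim Q$ if $Q'^{-1}Q$ meets $B_R$. This relation is symmetric, and each cell is related to at most $C_R$ cells.

There is $L_R\ge1$ with the following property: if $u,u'\in B_R$ both send $y$ within $\rho$ of $y'$, then $d(u^{-1}u'y,y)\le L_R\rho$. Let $m$ be the largest integer with $L_R\rho\le e^{-C_1m}$. Then $m\le n$. If $m<m_0$, then $\rho$ is bounded below in terms of $R$, and Lemma 2.1 gives the result.

Assume that $m\ge m_0$. Let $H'$ be the subgroup given by Lemma 3.1 for $(m,y)$, and let $H$ be its identity component. Put $M_Q=\sup_{b\in G}\mu^m(Q\cap bH)$. Two elements $b,b'$ lying in the same cell and in the same left coset of $H$ satisfy $b^{-1}b'\in H\cap B_1$. Thus (1) gives
$$\sum_QM_Q^2\le\mu^{2m}(H\cap B_1)\le(\sigma e^{-c_0})^{2m}.\tag{3}$$

A random element of law $\mu^n$ can be written $u=x^{-1}b$, with $x$ and $b$ independent of laws $\mu^{n-m}$ and $\mu^m$. Fix $x\in Q'$ and a cell $Q$. Consider the elements $b\in Q\cap\operatorname{supp}\mu^m$ for which $x^{-1}b$ lies in the set to be estimated. There are none unless $Q'\sim Q$. Any two of them satisfy $b^{-1}b'\in\Sigma\subset H'$, so together they have mass at most $N_0M_Q$.

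By Cauchy–Schwarz, (2) and (3), the probability to be estimated is at most
$$N_0\sum_{Q'\sim Q}\mu^{n-m}(Q')M_Q\le C_R\,\sigma^{n-m}(\sigma e^{-c_0})^m\le C_R\,\sigma^n\rho^{c_0/C_1}.$$
We take $\kappa=c_0/C_1$. ∎

## 4. A spectral gap at high frequencies

The aim of this section is the following statement.

**Theorem 4.1.** *There are $t_0$ and $\sigma_1<\sigma$ such that, for every unitary representation $\tau$ of $S$ and every $F$ with frequencies in $[t_0,\infty)$,*
$$\|\pi_\tau(\mu)F\|\le\sigma_1\|F\|.$$

We first treat vectors that are localised both in frequency and in space. We then remove the two localisations.

### 4.1. A mixing inequality

An inequality of the following kind is proved for the regular representation in [BISG]. We give a short proof that works in every representation. It rests on the square integrability of representations of the affine group of the line.

**Lemma 4.2.** *For unit vectors $v,v'$ of a unitary representation $\pi$, and for large $\Lambda$,*
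$$\Big(\int_{B_R}|\langle\pi(u)v,v'\rangle|^2du\Big)^{1/2}\le C_R\big(\|\pi(\Phi_\Lambda)v\|+\Lambda^{-1/2}\big).$$

*Proof.* Let $U_i=\int\pi(\exp(bX_i/\Lambda))\,\omega(b)\,db$. These are contractions, and $\pi(\Phi_\Lambda)=U_D\cdots U_1$. Hence
$$v=\pi(\Phi_\Lambda)v+\sum_i(1-U_i)\,U_{i-1}\cdots U_1v .$$
It is enough to bound the integral by $C_R/\Lambda$ when $v$ is replaced by $w=(1-U_i)w_0$, with $\|w_0\|\le1$.

Put $n_b=\exp(bX_i)$ and $a_s=\exp(sZ_i)$, so that $n_ba_s=a_sn_{e^{-s}b}$. Write $\pi(n_b)=\int e^{ib\zeta}\,dE(\zeta)$, and put $I_l=[l,l+1)$ for $l\in\mathbb Z$.

For any vectors $w',w''$, we have
$$\int_0^1|\langle\pi(n_b)w',w''\rangle|^2db\le C\sum_l\|E(I_l)w'\|^2\,\|E(I_l)w''\|^2.\tag{4}$$
Indeed, the matrix coefficient is the Fourier transform of a complex measure whose variation on $I_l$ is at most $\|E(I_l)w'\|\,\|E(I_l)w''\|$. To obtain (4), majorise $1_{[0,1]}$ by a non-negative integrable function whose Fourier transform is supported in $[-1,1]$, and expand the square.

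The operator $1-U_i$ is a spectral multiplier whose squared modulus at $\zeta$ is at most $C|\zeta|/\Lambda$. Also, the set of $s\in[0,1]$ with $e^{-s}\zeta\in I_l$ has length at most $e/|\zeta|$. It follows that, for every $l$,
$$\int_0^1\|E(I_l)\pi(a_s)w\|^2ds\le C/\Lambda .$$
Together with (4), this gives, for every unit vector $w''$,
$$\int_0^1\!\!\int_0^1|\langle\pi(n_ba_s)w,w''\rangle|^2\,db\,ds\le C/\Lambda .$$
Take $w''=\pi(u^{-1})v'$ and integrate over $u\in B_{R+C}$. Right invariance of Haar measure concludes the proof. ∎

### 4.2. Localised vectors

**Proposition 4.3.** *There is $c>0$ such that, for all $R,C_2\ge1$, the following holds for every sufficiently large integer $t$. Let $v$ be a unit vector of a unitary representation $\pi$ such that*

1. *$\psi_v(g):=\langle\pi(g)v,v\rangle$ vanishes outside $B_R$;*
2. *$\|\pi(g)v-v\|\le C_2e^t\,d(1,g)$ for all $g$;*
3. *$\|\pi(\Phi_\Lambda)v\|\le C_2e^{-t/2}$, where $\Lambda=e^{t/2}$.*

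*Then $\|\pi(\mu)v\|\le\sigma e^{-c}$.*

It is essential that $c$ does not depend on $R$ or $C_2$.

*Proof.* Take $\kappa$ from Proposition 3.2, and take $\varepsilon_0$ from Lemma 2.4 with $\alpha=1/16$. Let $L=2^{\lceil D/\varepsilon_0\rceil}$. These numbers do not depend on $R$ or $C_2$. In this proof, $C'$ denotes constants that may depend on $R$ and $C_2$.

Put $n=2t$ and $\delta=e^{-n}$, and consider the measure
$$\theta=\sigma^{-n}\,\mu^n|_{B_R}.$$
It is symmetric, and its total mass $\theta(G)$ is at most $C'$. By Jensen's inequality for the spectral measure of $v$, and by assumption 1,
$$\|\pi(\mu)v\|^n\le\langle\pi(\mu)^nv,v\rangle=\sigma^n\langle\pi(\theta)v,v\rangle.\tag{5}$$

If $\theta(G)\le\delta^{\varepsilon_0/2}$, the last scalar product is at most $\delta^{\varepsilon_0/2}$. Otherwise, let $\nu=\theta/\theta(G)$. Proposition 3.2 gives
$$\nu\{u:d(uy,y')\le\rho\}\le C'\delta^{-\varepsilon_0/2}\rho^\kappa\qquad(y,y'\in Y,\ \rho\ge\delta).$$
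Since this bound is uniform in $y$, it also holds for every convolution power of $\nu$.

Let $H$ be a proper closed connected subgroup. It fixes a point $y\in Y$: its Lie algebra if $H\neq\{1\}$, and any point otherwise. Every $u\in H^{(\rho)}\cap B_{LR}$ satisfies $d(uy,y)\le C'\rho$. So for large $t$, conditions 1 and 3 of Lemma 2.4 hold for each of $\nu,\nu^2,\nu^4,\dots,\nu^{L/2}$.

The norms $\|\nu^l*P_\delta\|_2$ are non-increasing in $l$ and are at most $\delta^{-D}$. Iterating Lemma 2.4 therefore yields
$$\|\nu^L*P_\delta\|_2\le\delta^{-1/16}=e^{t/8}.$$

By Lemma 4.2 and assumptions 1 and 3, we have $\|\psi_v\|_{L^2(G)}\le C'e^{-t/4}$. By assumption 2, multiplying the argument of $\psi_v$ on the right by an element of $\operatorname{supp}P_\delta$ changes its value by at most $C'e^{t}\delta$. Since $L$ is even, Jensen's inequality gives
$$|\langle\pi(\nu)v,v\rangle|^L\le\int\psi_v\,d\nu^L\le\|\nu^L*P_\delta\|_2\,\|\psi_v\|_2+C'e^{-t}\le C'\delta^{1/16}.$$

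In both cases, $\langle\pi(\theta)v,v\rangle\le C'e^{-2cn}$, where
$$2c=\min\Big(\frac{\varepsilon_0}2,\frac1{16L}\Big).$$
Insert this in (5) and take $n$-th roots. ∎

### 4.3. Proof of Theorem 4.1

Let $c$ be given by Proposition 4.3. Choose $\varepsilon>0$ such that
$$\sigma_1^2:=(\sigma e^{-c}+\varepsilon)^2+\varepsilon<\sigma^2 .$$
Take $R$, $C_0$ and $\iota$ from Lemma 2.2 for this $\varepsilon$. Write $\pi=\pi_\tau$, and fix an integer $\ell\geq1$.

*A single band.* Let $F$ be a unit vector with frequencies in $[t,t+\ell)$, and let $v=\iota F$. By Lemmas 2.2 and 2.3,
$$\|\pi'(g)v-v\|\le(Ce^{t+\ell}+C_0)\,d(1,g),\qquad \|\pi'(\Phi_\Lambda)v\|\le C\Lambda e^{-t}+CC_0\Lambda^{-1}.$$
Thus Proposition 4.3 applies to $v$, with $C_2$ depending only on $\ell$ and $C_0$. For all $t$ beyond a bound independent of $\tau$, we get
$$\|\pi(\mu)F\|\le\|\pi'(\mu)v\|+\varepsilon\le\sigma e^{-c}+\varepsilon.\tag{6}$$

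*All bands.* Let $F$ be a unit vector with frequencies in $[t_0,\infty)$. For an interval $I$, put $F_I=\sum_{j\in I}\Pi_jF$. There are $\ell$ partitions of $\mathbb Z$ into intervals of length $\ell$. The average of $\sum_I\|\pi(\mu)F_I\|^2$ over these partitions is
$$\sum_{i,j}\Big(1-\frac{|i-j|}{\ell}\Big)_+\langle\pi(\mu)^2\,\Pi_iF,\Pi_jF\rangle .$$
By Lemma 2.3(3), this differs from $\|\pi(\mu)F\|^2$ by at most $C/\ell$.

Choose $\ell$ so that $C/\ell\le\varepsilon$. Then choose $t_0$ so that (6) holds for all $t\ge t_0-\ell$. We obtain $\|\pi(\mu)F\|^2\le\sigma_1^2$. ∎

### 4.4. Proof of Theorem 1.7

In the regular representation, the projection on frequencies less than $t_0$ is compact when restricted to functions supported in a fixed compact set. This is the adjoint form of Rellich's theorem. Theorem 4.1 therefore shows that 1 implies 2.

Conversely, assume 2, and let $H$ be a proper closed connected subgroup. For $0<\rho\le\frac12$, put
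$$E=HB_\rho\cap B_1,\qquad E'=HB_\rho\cap B_2 .$$
A maximal $\frac12$-separated subset of $H\cap B_3$ has bounded cardinality, and the translates of $E$ by its elements cover $E'$. Hence $|E'|\le C|E|$, uniformly in $H$ and $\rho$.

For $h\in H\cap B_1$ we have $hE\subset E'$. Setting $F_\rho=|E|^{-1/2}1_E$, we obtain
$$\mu^{2n}(H\cap B_1)\le|E|^{-1}\langle T^{2n}1_E,1_{E'}\rangle\le C\,\|T^{2n}F_\rho\|.$$
Fix $n$ and let $\rho\to0$. Then $|E|\to0$. So for each $l$, the vectors $T^lF_\rho$ tend weakly to $0$ and have supports in a fixed compact set. Applying 2 repeatedly gives $\mu^{2n}(H\cap B_1)\le C\sigma'^{\,2n}$. Thus $\sigma_*\le\sigma'<\sigma$. ∎

## 5. The top of the spectrum

We now show that vectors almost realising the norm $\sigma$ all resemble a single positive eigenfunction.

**Lemma 5.1.** *Let $\pi_j=\pi_{\tau_j}$ be a sequence of induced representations, and let $F_j$ be unit vectors with $\|\pi_j(\mu)F_j\|\to\sigma$. Then*
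$$\lim_{\eta\to0}\ \limsup_{j\to\infty}\ \sup_{g\in B_\eta}\|\pi_j(g)F_j-F_j\|=0 .$$

*Proof.* The operator $W=\sigma^2-\pi_j(\mu)^2$ is non-negative, so $\|WF_j\|\to0$. Take $t\ge t_0$. Let $\chi=\sum_i\chi_i\Pi_i$, where $\chi_i$ equals $0$ for $i\le t$, equals $1$ for $i\ge2t$, and is affine in between. Lemma 2.3(3) gives $\|W\chi-\chi W\|\le C/t$. By Theorem 4.1,
$$(\sigma^2-\sigma_1^2)\|\chi F_j\|^2\le\langle W\chi F_j,\chi F_j\rangle\le(\|WF_j\|+C/t)\,\|\chi F_j\|.$$
So $\limsup_j\|\chi F_j\|\le C/t$. The vector $(1-\chi)F_j$ has frequencies at most $2t$, so $B_\eta$ moves it by at most $Ce^{2t}\eta$. Let $\eta\to0$, and then $t\to\infty$. ∎

**Lemma 5.2.** *The number $\sigma$ is a simple eigenvalue of $\pi_{\mathbf 1}(\mu)$. It has a unit eigenfunction $\phi$ that is positive almost everywhere and right $M$-invariant. Every sequence of non-negative unit vectors $F_j\in L^2(K)$ with $\langle\pi_{\mathbf 1}(\mu)F_j,F_j\rangle\to\sigma$ converges to $\phi$.*

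*Proof.* The group $K$ acts on $L^2(K)$ by translations. By Lemma 5.1 and the Riesz–Kolmogorov criterion, every sequence of unit vectors with $\|\pi_{\mathbf 1}(\mu)F_j\|\to\sigma$ is therefore relatively compact.

Since $\pi_{\mathbf 1}(\mu)$ preserves positivity and has norm $\sigma$, sequences as in the statement exist. Their limit points are non-negative eigenfunctions with eigenvalue $\sigma$.

The set where such an eigenfunction is positive is $\Gamma$-invariant up to null sets. By density it is $G$-invariant up to null sets, so it has full measure.

If $F$ is a real eigenfunction for $\sigma$, then $|F|$ also attains the norm and is an eigenfunction. So are the positive and negative parts of $F$. Hence $F$ has constant sign, and the eigenspace is a line. The remaining assertions follow, because right translation by $M$ commutes with $\pi_{\mathbf 1}$. ∎

Define the continuous, strictly positive function
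$$\psi_0(g)=\langle\pi_{\mathbf 1}(g)\phi,\phi\rangle=\langle\varpi_0(g)\phi,\phi\rangle .$$

**Proposition 5.3.** *Let $\epsilon=\pm1$, and let $F_j$ be unit vectors of representations $\pi_j=\pi_{\tau_j}$ with $\|\pi_j(\mu)F_j-\epsilon\sigma F_j\|\to0$. Then $\epsilon=1$, and the functions $\psi_j(g)=\langle\pi_j(g)F_j,F_j\rangle$ converge pointwise to $\psi_0$.*

*Proof.* By Lemmas 2.2(1) and 5.2, $|F_j|\to\phi$. Hence $\limsup_j|\psi_j(g)|\le\psi_0(g)$ for every $g$. On the other hand, for each $n$,
$$\int\epsilon^n\psi_j\,d\mu^n\longrightarrow\sigma^n=\int\psi_0\,d\mu^n .$$
It follows that $\epsilon^n\psi_j(\gamma)\to\psi_0(\gamma)$ for every $\gamma\in\operatorname{supp}\mu^n$.

The products of an even number of generators form a subgroup of index at most $2$ in $\Gamma$. This subgroup is dense, because $G$ is connected. The products of an odd number of generators form one of its cosets, so they are dense too. If $\gamma$ is an odd product close to $1$, Lemma 5.1 shows that $\psi_j(\gamma)$ is close to $1$ for large $j$. This forces $\epsilon=1$.

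We thus have convergence on $\Gamma$, and Lemma 5.1 extends it to $G$. ∎

Let $\mathcal H'$ be the orthogonal complement in $L^2(G)$ of the subrepresentation of $\lambda$ generated by the $K$-fixed vectors.

**Proposition 5.4.** *For every sufficiently small $r_0>0$, there is $\sigma'<\sigma$ such that:*

1. *$\|T|_{\mathcal H'}\|\le\sigma'$;*
2. *$\|\varpi_r(\mu)\|\le\sigma'$ when $|r|>r_0$;*
3. *when $|r|\le r_0$, the operator $\varpi_r(\mu)$ has a simple eigenvalue $\beta(r)$ with unit eigenvector $\phi_r$, and the rest of its spectrum lies in $[-\sigma',\sigma']$. Both depend smoothly on $r$, and $\beta(0)=\sigma$, $\phi_0=\phi$.*

*Proof.* If point 1 failed for every $\sigma'<\sigma$, then $\mathcal H'$ would contain a sequence as in Proposition 5.3. Since $\mathcal H'$ has no $K$-fixed vector, $\int_K\psi_j=0$. This contradicts $\int_K\psi_0>0$.

If point 2 failed for every $\sigma'<\sigma$, there would be such a sequence in representations $\varpi_{r_j}$ with $|r_j|>r_0$. The $K$-fixed vectors of $\varpi_r$ are the constants. Therefore
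$$\int_K\!\int_K\psi_j(kgk')\,dk\,dk'=|\langle F_j,1\rangle|^2\,\varphi_{r_j}(g),\qquad \varphi_r(g):=\int_KJ(g,k)^{1/2}e^{ir(a(g,k))}dk .$$
The same identity holds for $\psi_0$, with $\langle\phi,1\rangle>0$. Taking first $g=1$, we deduce that $\varphi_{r_j}\to\varphi_0$ pointwise.

Let $f\ge0$ be a non-zero element of $C_c(G)$. The function $r\mapsto\int f\varphi_r$ is the Fourier transform of a non-zero, non-negative integrable function on $\mathfrak a$. By the Riemann–Lebesgue lemma, its modulus on $\{|r|\ge r_0\}$ stays bounded away from its value at $0$. This is a contradiction.

For point 3, Proposition 5.3 excludes $-\sigma$ from the spectrum of $\varpi_0(\mu)$. The compactness and simplicity established in Lemma 5.2 exclude $\sigma$ from its spectrum on $\phi^\perp$. The map $r\mapsto\varpi_r(\mu)$ is analytic in operator norm, with self-adjoint values. The usual perturbation theory of an isolated simple eigenvalue now applies. ∎

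Since $\beta(r)\le\sigma=\beta(0)$, there is a non-negative quadratic form $\mathcal Q$ on $\mathfrak a^*$ such that
$$\beta(r)=\sigma\,(1-\mathcal Q(r))+O(|r|^3).$$

**Lemma 5.5.** *The form $\mathcal Q$ is positive definite.*

*Proof.* Suppose that $\mathcal Q(r)=0$. For small real $s$, write $F_s=\phi_{sr}=|F_s|e^{i\vartheta_s}$ with $\vartheta_s\in(-\pi,\pi]$. Since $\langle\varpi_0(\mu)|F_s|,|F_s|\rangle\le\sigma$, we have
$$\sigma-\beta(sr)\ge\sum_g\mu(g)\int_KJ(g,k)^{1/2}\,|F_s(k)|\,|F_s(g\cdot k)|\,\big(1-\cos\Theta_s(g,k)\big)\,dk,$$
where
$$\Theta_s(g,k)=s\,r(a(g,k))+\vartheta_s(k)-\vartheta_s(g\cdot k).$$

Along some sequence $s\to0$, the quotient $(F_s-\phi)/s$ converges almost everywhere to a function $F'$. Since $\phi>0$, the functions $\vartheta_s/s$ then converge almost everywhere to $b=\operatorname{Im}F'/\phi$. Divide the inequality by $s^2$ and apply Fatou's lemma. For each $g\in\operatorname{supp}\mu$, we get
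$$r(a(g,k))=b(g\cdot k)-b(k)\quad\text{for almost every }k.\tag{7}$$

The elements $g$ satisfying (7) form a subgroup, by the cocycle identity. This subgroup is closed, by continuity in measure, so it equals $G$. Taking $g\in K$ shows that $b$ is almost everywhere constant. By continuity, $r(a(g,k))$ then vanishes identically. Taking $g\in A$ and $k=1$ gives $r=0$. ∎

## 6. Proof of the local limit theorem

We use the following standard facts about Harish-Chandra's Plancherel formula (see [GV] and [Kn]).

- The representations $\varpi_r$ are irreducible. They make up the part $\mathcal H'^\perp$ of $L^2(G)$, with Plancherel density $\mathrm{pl}(r)$ equal to a positive constant times $|\mathbf c(r)|^{-2}$, where $\mathbf c$ is Harish-Chandra's function.
- By the Gindikin–Karpelevich formula,
$$\mathrm{pl}(r)=b_0(r)\prod_\alpha\langle\alpha,r\rangle^2 .$$
The product runs over the indivisible positive restricted roots, and $b_0$ is continuous and positive near $0$.

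Let $f_1,f_2\in C_c(G)$ be real, and let $f=f_2*\check f_1$, where $\check f_1(g)=f_1(g^{-1})$. Then $\langle\lambda(g)f_2,f_1\rangle=f(g^{-1})$.

For a polynomial $h$, the contribution of $\mathcal H'^\perp$ to $\langle h(T)f_2,f_1\rangle$ is
$$\int_{\mathfrak a^*}\operatorname{tr}\big(h(\varpi_r(\mu))\,\varpi_r(f_2)\,\varpi_r(f_1)^*\big)\,\mathrm{pl}(r)\,dr .$$
Moreover, $\int\|\varpi_r(f_i)\|_{HS}^2\,\mathrm{pl}(r)\,dr\le\|f_i\|_2^2$. Proposition 5.4 and Cauchy–Schwarz therefore give
$$\langle h(T)f_2,f_1\rangle=\int_{|r|\le r_0}h(\beta(r))\,\langle\varpi_r(f)\phi_r,\phi_r\rangle\,\mathrm{pl}(r)\,dr+O\Big(\max_{[-\sigma',\sigma']}|h|\Big).\tag{8}$$
The implied constant does not depend on $h$.

By Lemma 5.5, we may choose $r_0$ so small that $0<\beta(r)\le\sigma e^{-\mathcal Q(r)/2}$ for $|r|\le r_0$. Take $h(x)=x^n$. By symmetry of $\mu$, the left side of (8) is $\int f\,d\mu^n$. Replace $r$ by $r/\sqrt n$ in the integral. Dominated convergence gives
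$$n^{p/2}\sigma^{-n}\int f\,d\mu^n\longrightarrow c_\mu\,\langle\varpi_0(f)\phi,\phi\rangle=c_\mu\int f\,\psi_0,$$
where
$$c_\mu=b_0(0)\int_{\mathfrak a^*}e^{-\mathcal Q(r)}\prod_\alpha\langle\alpha,r\rangle^2\,dr>0 .$$

Applying this to non-negative functions $f_2*\check f_1$ shows that the measures $n^{p/2}\sigma^{-n}\mu^n$ are uniformly bounded on each compact set. Every real function in $C_c(G)$ is a uniform limit of such convolutions, with supports in a fixed compact set. The convergence therefore holds on all of $C_c(G)$. This proves Theorem 1.3, with $\psi=c_\mu\psi_0$. ∎

## 7. The hyperbolic plane

In this section $G=PSL(2,\mathbb R)$, so $p=3$. By Lemma 2.1, the two definitions of $\sigma$ in the introduction agree. We use Kesten's results [Ke]: $\sigma_\Gamma$ is the norm of $\mu$ on $\ell^2(\Gamma)$, and it equals $\sqrt{2k-1}/k$ for the simple random walk on a free group of rank $k$.

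### 7.1. The exact criterion

*Proof of Corollary 1.4.* A proper closed connected subgroup $H$ of $G$ is solvable, so $\Gamma\cap H$ is amenable. The representation $\ell^2(\Gamma/(\Gamma\cap H))$ is therefore weakly contained in $\ell^2(\Gamma)$. This gives $\mu^{2n}(H)\le\sigma_\Gamma^{2n}$. Hence $\sigma_*=\sigma_\Gamma$, and Theorem 1.3 applies.

For the converse we use a theorem of Gouëzel [Go]. For a symmetric, finitely supported probability measure generating a non-elementary hyperbolic group, $n^{3/2}\sigma_\Gamma^{-n}\mu^n(\{1\})$ has a positive limit along even $n$. If $\sigma_\Gamma=\sigma$, a limit of the measures $n^{3/2}\sigma^{-n}\mu^n$ must therefore have an atom at $1$, and cannot have a density. ∎

### 7.2. Counting in free groups

*Proof of Corollary 1.5.* Let $\mu$ be the simple random walk, and put $q=2k-1$. We use the classical relation between spheres and powers of $\mu$ that underlies Grigorchuk's cogrowth formula [Gr]:
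$$\sum_{|\gamma|=n}\lambda(\gamma)=h_n(T),\qquad\text{where}\qquad\sum_{n\ge0}h_n(x)y^n=\frac{1-y^2}{1-(q+1)xy+qy^2}.$$
For $x\ge\sigma_\Gamma=2\sqrt q/(q+1)$, let $\zeta(x)\ge\sqrt q$ be the larger root of $\zeta^2-(q+1)x\zeta+q=0$. The generating function gives the following two estimates.

- For $x_0\ge\sigma_\Gamma$, $|x|\le x_0$ and $n\geq1$, we have $|h_n(x)|\le Cn\,\zeta(x_0)^n$.
- Uniformly on compact subsets of $(\sigma_\Gamma,\infty)$, we have $h_n(x)=b_1(x)\zeta(x)^n+O(q^{n/2})$, with $b_1$ continuous and positive.

The number of words of length $n$ in a fixed bounded set is at most a constant times $\|h_n(T)\|$. If $\sigma=\sigma_\Gamma$, the first estimate would give $z\le\sqrt q$. Hence $\sigma>\sigma_\Gamma=\sigma_*$, and (8) holds.

Choose $r_0$ so small that $\beta(r)>\sigma_\Gamma$ for $|r|\le r_0$, and take $\sigma'\ge\sigma_\Gamma$. Apply (8) with $h=h_n$. Since $\zeta'(\sigma)>0$, the function $\zeta(\beta(r))$ has a non-degenerate maximum at $0$. The argument of Section 6 gives a constant $c'>0$ such that
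$$n^{3/2}\zeta(\sigma)^{-n}\sum_{|\gamma|=n}f(\gamma)\longrightarrow c'\int f\,\psi_0\qquad\text{for all }f\in C_c(G).$$
In particular $z=\zeta(\sigma)$. Projecting to $\mathbb H^2=G/K$ proves the corollary, with $\Psi(go)$ proportional to $\int_K\psi_0(gk)\,dk$. ∎

### 7.3. Examples

*Proof of Corollary 1.6.* Represent $g$ by a matrix in $SL(2,\mathbb R)$, and average over unit vectors $v\in\mathbb R^2$. Jensen's inequality gives
$$\langle\pi_{\mathbf 1}(g)1,1\rangle=\int\|gv\|^{-1}dv\ge\Big(\int\|gv\|^2dv\Big)^{-1/2}=(\cosh d(o,go))^{-1/2}.$$
By Lemma 2.2(3),
$$\sigma\ge\sum_g\mu(g)\,(\cosh d(o,go))^{-1/2}.\tag{9}$$
In case 1, the right side exceeds $\sqrt{2k-1}/k=\sigma_\Gamma$. For the matrices given after Corollary 1.6, we have $\cosh d(o,go)=1+t^2/2<4/3$.

For case 2, we use Breuillard's uniform Tits alternative [Br]. There is an absolute constant $N_2$ such that, whenever a finite symmetric subset of $SL(2,\mathbb C)$ generates a group that is not virtually solvable, two words of length at most $N_2$ generate a non-abelian free group.

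By Kesten's formula, every unit vector $F\in\ell^2(\Gamma)$ is moved by at least $1/2$ by one of these two words. It is therefore moved by at least $1/(2N_2)$ by some element of $\operatorname{supp}\mu$. Thus
$$\langle\mu*F,F\rangle=1-\frac12\sum_g\mu(g)\,\|gF-F\|^2\le1-\frac{w}{8N_2^2}.$$
Convolution by $\mu$ is self-adjoint and preserves positivity, so $\sigma_\Gamma\le1-w/(8N_2^2)$. By (9), we have $\sigma>\sigma_\Gamma$ as soon as $\varepsilon(w)$ is small enough. ∎
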